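# Absolute continuity of stationary measures for an open and dense set of random diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least two, an open and dense set of laws of i.i.d. random $C^2$ diffeomorphisms has the following properties. All stationary measures are absolutely continuous, finitely many are ergodic, and, up to a finite period, the walk equidistributes exponentially fast from every point. The laws may be finitely supported and arbitrarily dissipative, and no expansion is assumed. The same holds for noise along one generic vector field, added to any smooth diffeomorphism whose fixed points are hyperbolic. We also obtain open sets of absolutely continuous self-affine measures and Furstenberg measures.

## 1. Introduction

### 1.1 Results

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $d\ge2$, with normalized volume $m$ and distance $|x-x'|$. We write $H^s$ for the Sobolev space with norm $\|u\|_s=\|(1+\Delta)^{s/2}u\|_{L^2}$, and $W_1$ for the Wasserstein distance.

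A probability measure $\nu$ on $\mathrm{Diff}^2(M)$, called a *law*, drives the Markov chain $x_n=g_n(x_{n-1})$, where the $g_n$ are independent with law $\nu$. Let $\nu^k$ be the law of $g_k\circ\dots\circ g_1$, and put
$$L\mu=\int g_*\mu\,d\nu(g),\qquad P\phi=\int\phi\circ g\,d\nu(g).$$
A probability measure $\mu$ is *stationary* if $L\mu=\mu$.

Yarmola [Y] asked when all stationary measures of a degenerate random perturbation are absolutely continuous, and whether this is generic. We show that a stronger property is open and dense, even for noise taking finitely many values.

**Definition.** A law is *regular* if there are $\delta>0$, $q\in\mathbb N$, $C>0$ and $\theta<1$ such that:

- **(R1)** Every stationary measure has a density in $H^\delta\subset L^2$, and only finitely many are ergodic.
- **(R2)** For every probability measure $\mu$, including every point mass, there is a probability measure $\mu_\infty$ with density in $H^\delta$ such that $W_1(L^{qn}\mu,\mu_\infty)\le C\theta^n$ for all $n$.
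- **(R3)** For every $x_0$, almost surely $\frac1n\sum_{j<n}\delta_{x_j}$ converges to one of the ergodic stationary measures.

A Borel set $K\subset\mathrm{Diff}^2(M)$ is *bounded* if its elements and their inverses have uniformly bounded $C^2$ norms. It then has compact closure in $\mathrm{Diff}^1(M)$. Let $\mathcal P(K)$ be the space of laws on $K$, with the weak topology induced by the $C^1$ topology.

**Theorem A.** *Let $r\in\{2,3,\dots,\infty\}$, and let $\mathcal O\subset\mathrm{Diff}^r(M)$ be open and bounded. The regular laws contain an open and dense subset of $\mathcal P(\mathcal O)$. This subset is also open and dense for the weak topology induced by the $C^r$ topology.*

Finitely supported laws are dense in this open set. The set $\mathcal O$ may be an arbitrarily small neighbourhood of any diffeomorphism.

The open set can be located explicitly. Let $\mathcal F$ be the bundle of frames $e:\mathbb R^d\to T_xM$. Diffeomorphisms act on it by $ge=D_xg\circ e$, commuting with the right action of $GL_d(\mathbb R)$. Let $m_{\mathcal F}$ be the right-invariant volume obtained from $m$ and Haar measure. Call $\nu_0$ *nondegenerate* if there are $N,C$ such that, for every frame $e$, the distribution of $ge$ under $\nu_0^N$ is at most $C\,m_{\mathcal F}$.

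**Theorem B.** *Let $K$ be bounded and let $\nu_0\in\mathcal P(K)$ be nondegenerate. Then all laws in a neighbourhood of $\nu_0$ in $\mathcal P(K)$ are regular, and their stationary densities form a bounded subset of $H^\delta$ for some $\delta>0$. If $\nu_0$ has a unique stationary measure, so does every nearby $\nu$, and the stationary density converges in $L^2$ as $\nu\to\nu_0$.*

Now consider Yarmola's model. Let $f$ be a diffeomorphism, $V$ a vector field with flow $\varphi_t$, and $\kappa$ a probability measure on $[-\epsilon,\epsilon]$. Let $\nu_\kappa$ be the law of $\varphi_t\circ f$, where $t$ has distribution $\kappa$.

**Theorem C.** *Let $f$ be any $C^\infty$ diffeomorphism of $M$. There is a residual set $\mathcal R$ of $C^\infty$ vector fields such that the following holds for all $V\in\mathcal R$ and all $\epsilon>0$.*

*(a) For uniform $\kappa$, the singular part of any stationary measure is carried by those orbits of $V$ that consist entirely of fixed points of $f$.*

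*Suppose also that the fixed points of $f$ are hyperbolic, as they are for every Anosov diffeomorphism. Then $\mathcal R$ is open and dense, and:*

*(b) For uniform $\kappa$, every stationary measure has a $C^\infty$ density.*

*(c) The law $\nu_\kappa$ is regular for all $\kappa$ in a weakly open and dense set containing the uniform distribution. In particular, it is regular when $\kappa$ is uniform on the finite set $\{\epsilon i/n:|i|\le n\}$ and $n$ is large. If $f$ is topologically transitive, the stationary measure is unique for all $\kappa$ near the uniform distribution.*

**Corollary D.** *Let $d\ge2$. Let $K$ be a compact subset of $SL_{d+1}(\mathbb R)$ acting on $\mathbb{RP}^d$, or a compact set of invertible affine contractions of $\mathbb R^d$. Let $\nu_0\in\mathcal P(K)$ have bounded density with respect to Haar measure. For every $\nu\in\mathcal P(K)$ weakly close to $\nu_0$, every $\nu$-stationary measure has an $L^2$ density.*

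Thus there are nonempty open sets of finite weighted tuples all of whose Furstenberg measures, respectively self-affine measures, are absolutely continuous.

The number of maps cannot be fixed in advance. If $n$ maps send a closed ball into its interior with Jacobians below $1/n$, there is a singular stationary measure, and this condition is open. We make no claim in dimension one.

### 1.2 Previous work

For noise with transition densities, finiteness and smoothness results go back to Araújo [A] and Zmarrou–Homburg [ZH]. Yarmola [Y] proved absolute continuity for uniform noise along a generic $C^2$ vector field in two cases: hyperbolic toral automorphisms, and Anosov diffeomorphisms with codimension-one stable foliation.

For general laws, including finitely supported ones, the best results I know are the following.

- Gorodetski–Kleptsyn–Monakov [GKM] prove that, without a common invariant measure, stationary measures have positive Frostman exponent.
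- On surfaces, Brown–Lee–Obata–Ruan [BLOR], building on [BRH], prove absolute continuity under expansion on average and restrictions on dissipation. Their main applications are near volume-preserving laws.
- For volume-preserving laws, Brown–Eskin–Filip–Rodriguez Hertz [BEFRH] classify stationary measures under expansion and hyperbolicity hypotheses. DeWitt–Dolgopyat [DD] and DeWitt–Dolgopyat–Zhang [DDZ] prove spectral gaps. In [DD], exponential mixing is shown to be open and dense among such laws, and absolutely continuous stationary measures are obtained for small dissipative perturbations.
- Bénard–Zhang [BZ] treat, in every dimension, laws weakly close to a volume-preserving law satisfying gap, pinching and ergodicity conditions. They obtain a unique atom-free stationary measure, which is absolutely continuous under a coexpansion condition, and equidistribution without a rate.
- Ben Ovadia [BO] obtains quasi-compactness and dimension bounds for dissipative systems under an expansion hypothesis.

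These results cover particular laws with few generators that our theorems do not reach. What is new here is absolute continuity on an open and dense set of *all* laws, with no expansion and no closeness to volume preservation, together with an exponential rate from every point. Theorem C removes the Anosov hypotheses of [Y] in the smooth category and allows atomic noise.

Earlier absolute continuity results for finitely generated Furstenberg and self-similar measures concern typical parameters or use arithmetic input; see [BPS, Bo, BQ, Ki, KK]. I know of none valid on an open set of parameters.

### 1.3 Method

We define two finite-time quantities $\Theta$ and $\Upsilon_\tau$ that depend continuously on the law. The first bounds the action of $L$ on high frequencies in $L^2$ (§3). The second controls Riesz energies and brings arbitrary measures into $H^{-\delta}$ (§4). Each is the *product* of a forward and a backward average. This is why $\Theta$ can be made small using only the nonconformality of long compositions, whatever the signs of the Lyapunov exponents (§2).

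Symbol estimates for transfer operators appear in [T, DD], and energy contraction appears in [GKM].

We use the standard facts that stationary measures have ergodic decompositions and that distinct ergodic ones are mutually singular. Constants $C$ may change from line to line.

## 2. Two finite-time quantities

Put $J_g(x)=|\det D_xg|$. Let $Z=\mathbb P(T^*M)$ and $Z'=\mathbb P(TM)$, with the probability volumes given by $m$ and the rotation-invariant measures on the fibres. We represent their points by unit covectors $(x,\xi)$ and unit vectors $(x,v)$.

An invertible matrix $B$ acts on projective space with Jacobian $|\det B|\,|B\xi|^{-d}$. Hence
$$\int|\det B|\,|B\xi|^{-d}\,d\xi=1.\tag{1}$$
A diffeomorphism $g$ acts on $Z$ through $(D_xg)^{-T}$. Setting $\rho_g(x,\xi)=|(D_xg)^{-T}\xi|$, its Jacobian on $Z$ is $\rho_g^{-d}$. Define multiplicative cocycles on $Z$ by
$$\alpha_g=J_g^{-1/2}\rho_g^{-d/2},\qquad\beta_g=J_g^{1/2}\rho_g^{-d/2}.$$
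Since $\beta_{g^{-1}}\circ g=1/\beta_g$, we have
$$J_g\,\alpha_g\,(\beta_{g^{-1}}\circ g)=1,\qquad\int_Z\beta_{g^{-1}}=\int_Z\alpha_g.\tag{2}$$

Write $\mathbb E_\nu$ for the average over $g$ with law $\nu$. For $0<\tau<1$, set
$$\Theta(\nu)=\sup_Z\mathbb E_\nu\alpha_g\cdot\sup_Z\mathbb E_\nu\beta_{g^{-1}},$$
$$\Upsilon_\tau(\nu)=\sup_M\mathbb E_\nu J_{g^{-1}}^\tau\cdot\sup_{(x,v)\in Z'}\mathbb E_\nu\Big[J_g(x)^\tau\big(1+|D_xg\,v|^{-\tau d}\big)\Big].$$
The integrands are jointly continuous in the point and in $g\in\mathrm{Diff}^1(M)$. So, for bounded $K$ and fixed $k$, both $\Theta(\nu^k)$ and $\Upsilon_\tau(\nu^k)$ are continuous on $\mathcal P(K)$.

**Proposition 1.** *If $\nu_0\in\mathcal P(K)$ is nondegenerate, then $\inf_k\Theta(\nu_0^k)=0$, and $\inf_k\Upsilon_\tau(\nu_0^k)=0$ for every $\tau\in(0,1)$.*

*Proof.* Write $\mathbb E_k=\mathbb E_{\nu_0^k}$.

**Step 1: suprema are bounded by integrals.** Let $Y$ be $M$, $Z$ or $Z'$. There is an equivariant submersion $\mathcal F\to Y$ that maps the orthonormal frames onto $Y$. Products of $N$ elements of $K$ map these frames into a fixed compact set. Nondegeneracy therefore gives
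$$\mathbb E_N\,\psi(gy)\le C\int_Y\psi$$
for all $y$ and all continuous $\psi\ge0$. The same bound holds with $g^{-1}$ in place of $g$. Indeed, for every continuous $\phi\ge0$, a change of variables gives
$$\int\phi\;\mathbb E_N(\psi\circ g^{-1})\le C\int\psi\;\mathbb E_N(\phi\circ g)\le C\int\phi\int\psi.$$

Let $w_g(y)>0$ be a continuous cocycle, so that $w_{gh}(y)=w_g(hy)w_h(y)$. Applying these bounds to $\psi=\mathbb E_kw_{g^{\pm1}}$ yields
$$\sup_Y\mathbb E_{k+N}\,w_{g^{\pm1}}\le C\,\mathbb E_k\int_Yw_{g^{\pm1}},\tag{3}$$
with $C$ independent of $k$. By (2),
$$\Theta(\nu_0^{k+N})\le C\Big(\mathbb E_k\int_Z\alpha_g\Big)^2.\tag{4}$$
Jensen's inequality and (1) give $\int J_g^\tau\le1$ and $\int_{Z'}(J_g|Dg\,v|^{-d})^\tau\le1$. Also $\int J_{g^{-1}}^\tau=\int J_g^{1-\tau}$. So (3) gives
$$\Upsilon_\tau(\nu_0^{k+N})\le C\,\mathbb E_k\int_MJ_g^{1-\tau}\,dm.\tag{5}$$

**Step 2: derivatives escape to infinity.** Let $H\subset GL_d(\mathbb R)$ be either the scalar matrices or the subgroup $\{|\det|=1\}$. Then $\mathcal F/H$ is a principal bundle with group $G=GL_d(\mathbb R)/H$. The identity component of $G$ is noncompact; in the scalar case this uses $d\ge2$.

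We claim that the chain on $\mathcal F/H$ has no stationary probability measure. Otherwise it has an ergodic one, $\pi$, which is absolutely continuous by nondegeneracy. Each right translate $\pi a$, $a\in G$, is ergodic and stationary. By continuity of translations in $L^1$, $\pi a\to\pi$ in total variation as $a\to1$. Distinct ergodic measures are singular, so $\pi a=\pi$ near the identity, and hence on the identity component. A compact set of measure greater than $1/2$ then meets all its translates under that component. This contradicts properness of the action.

The Markov operator on $\mathcal F/H$ preserves compactly supported continuous functions. Hence any vague limit of Cesàro averages of the distributions of the chain is a finite stationary measure, and so is zero. Start the chain from the uniform measure on orthonormal frames. We conclude that, for every $R$, the $\nu_0^k\otimes m$ measures of the sets
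$$\{\|D_xg\|\,\|(D_xg)^{-1}\|\le R\}\quad\text{and}\quad\{|\log J_g(x)|\le R\}\tag{6}$$
tend to zero in Cesàro mean.

**Step 3: conclusion.** Put $\Xi(B)=\int(|\det B|\,|B\xi|^{-d})^{1/2}d\xi$. Then $\Xi\le1$ by (1), and
$$\int_Z\alpha_g=\int_M\Xi\big((D_xg)^{-T}\big)\,dm.$$
Moreover, $\Xi(B)\to0$ as $\|B\|\|B^{-1}\|\to\infty$. To see this, normalize $\|B\|=1$ and pass to a subsequence converging to a nonzero singular matrix. The integrands tend to zero almost everywhere and are bounded in $L^2$ by (1), so they tend to zero in $L^1$. By (6), the right side of (4) has lower limit zero.

Finally,
$$J^{1-\tau}\le e^{-(1-\tau)R}+e^{(1-\tau)R}\mathbf 1_{\{|\log J|\le R\}}+e^{-\tau R}J.$$
Since $\int J_g\,dm=1$, (6) shows that the right side of (5) also has lower limit zero. ∎

## 3. High frequencies in $L^2$

Let $\mathfrak A$ be the norm closure, in the bounded operators on $L^2(M)$, of the classical pseudodifferential operators of order zero with even principal symbol. Write $C_g\phi=\phi\circ g$. We use two classical facts [S]:

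- $\mathfrak A$ contains the compact operators $\mathcal K$, and the principal symbol $\sigma$ induces a $*$-isomorphism $\mathfrak A/\mathcal K\cong C(Z)$.
- For smooth $g$ and $S\in\mathfrak A$,
$$C_gSC_g^{-1}\in\mathfrak A,\qquad\sigma(C_gSC_g^{-1})=\sigma(S)\circ g.\tag{7}$$

**Lemma 2.** *For $S\in\mathfrak A$, the map $g\mapsto C_gSC_g^{-1}$ is norm continuous on $\mathrm{Diff}^1(M)$. Consequently (7) holds for all $g\in\mathrm{Diff}^1(M)$.*

*Proof.* The operators with this continuity property form a closed unital subalgebra of $\mathfrak A$. It contains the rank-one operators, and hence $\mathcal K$. By Stone–Weierstrass, it suffices to show that it contains operators with real symbols separating the points of $Z$.

Let $\Pi$ be the orthogonal projection of $L^2$ one-forms onto the closed subspace $\mathrm dH^1$ of exact forms. Then $\Pi=\mathrm d\Delta^{-1}\mathrm d^*$ is pseudodifferential, and its symbol is the orthogonal projection onto $\mathbb R\xi$. For a smooth real vector field $X$ and one-form $\omega$, define $Su=(\Pi(u\omega))(X)$. Its symbol is $\xi(X)\langle\omega,\xi\rangle$, and these symbols separate the points of $Z$. We have
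$$C_gSC_g^{-1}u=\big(\Pi_g(u\,g^*\omega)\big)(g^*X),\qquad\Pi_g=g^*\,\Pi\,(g^*)^{-1}.$$

Pullback by a $C^1$ diffeomorphism preserves $\mathrm dH^1$. So $\Pi_g$ is the orthogonal projection onto $\mathrm dH^1$ for the inner product $\langle G_g\cdot,\cdot\rangle$, where $G_g$ is multiplication by $J_g(Dg)^{-1}(Dg)^{-T}$. Explicitly,
$$\Pi_g=(\Pi G_g\Pi+1-\Pi)^{-1}\Pi G_g.$$
The fields $G_g$, $g^*\omega$ and $g^*X$ depend continuously on $g$ in the uniform norm, which proves the continuity. The last assertion follows because smooth diffeomorphisms are $C^1$ dense. ∎

Let $Q_n$ be the spectral projection of $\Delta$ onto the eigenvalues greater than $n$.

**Proposition 3.** *Let $K_1\subset\mathrm{Diff}^1(M)$ be compact and let $\eta>0$. There is $n$ such that every probability measure $\nu$ on $K_1$ satisfies*
$$\|Q_nP_\nu Q_n\|_{L^2\to L^2}\le\Theta(\nu)^{1/2}+\eta.$$

*Proof.* Otherwise there are measures $\nu_n$ and unit vectors $u_n,v_n$ in the range of $Q_n$ with
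$$|\langle P_{\nu_n}u_n,v_n\rangle|>\Theta(\nu_n)^{1/2}+\eta.\tag{8}$$
Both sequences tend weakly to zero. Since $\mathfrak A$ is separable, we may pass to a subsequence along which $\langle Su_n,u_n\rangle$ and $\langle Sv_n,v_n\rangle$ converge for all $S\in\mathfrak A$. The limits are states vanishing on $\mathcal K$. They therefore equal $\int\sigma(S)\,d\lambda$ and $\int\sigma(S)\,d\lambda'$ for probability measures $\lambda,\lambda'$ on $Z$. These are the defect measures of Gérard and Tartar [G].

Define the continuous function
$$F(g)=\Big(\int\alpha_g\,d\lambda'\Big)^{1/2}\Big(\int\beta_{g^{-1}}\,d\lambda\Big)^{1/2}.$$
We claim that
$$|\langle C_gu_n,v_n\rangle|\le F(g)+o(1)\quad\text{uniformly in }g\in K_1.\tag{9}$$
By compactness, it suffices to check this along subsequences with $g_n\to g$.

Choose $A,B\in\mathfrak A$ with symbols $\alpha_g^{1/2}$ and $\beta_{g^{-1}}^{1/2}$, and put $T_h=AJ_h^{1/2}C_hBC_h^{-1}$. By Lemma 2, $T_{g_n}\to T_g$ in norm. By (2) and (7), $T_g$ has symbol $1$, so $T_g-1$ is compact. Therefore $\|T_{g_n}^*v_n-v_n\|\to0$, and
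$$\langle C_{g_n}u_n,v_n\rangle=\big\langle J_{g_n}^{1/2}C_{g_n}Bu_n,\;A^*v_n\big\rangle+o(1).$$
The operator $J_h^{1/2}C_h$ is unitary, and $\|Bu_n\|\,\|A^*v_n\|\to F(g)$. This proves (9).

By Cauchy–Schwarz, $\int F\,d\nu_n\le\Theta(\nu_n)^{1/2}$. Integrating (9) now contradicts (8). ∎

## 4. Contraction of energy

Fix $\tau\in(0,1)$ and put $b=\tau d$. For $0<\varepsilon\le1$ and a probability measure $\mu$, let
$$\mathcal E_\varepsilon(\mu)=\iint\max(|x-x'|,\varepsilon)^{-b}\,d\mu(x)\,d\mu(x').$$

**Proposition 4.** *There is $C_M$, depending only on $M$, with the following property. For every bounded $K$ there is $C_K$ such that, for all $\nu\in\mathcal P(K)$, all $\mu$ and all $\varepsilon$,*
$$\mathcal E_\varepsilon(L\mu)\le C_M\Upsilon_\tau(\nu)\,\mathcal E_\varepsilon(\mu)+C_K.$$

*Proof.* Let $c_\mu(r)=(\mu\otimes\mu)\{|x-x'|\le r\}$, so that
$$\mathcal E_\varepsilon(\mu)=\int_\varepsilon^\infty c_\mu(r)\,b\,r^{-b-1}dr.$$
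We use closed balls. If $|x-x'|\le r$, then $B(x,r)\subset B(x,2r)\cap B(x',2r)$. Hence, for $r\le1$,
$$c_{L\mu}(r)\le C_Mr^{-d}\int(L\mu)(B(y,2r))^2\,dm(y).\tag{10}$$
Put $a=\sup_M\mathbb E_\nu J_{g^{-1}}^\tau$. By Cauchy–Schwarz,
$$(L\mu)(B(y,2r))^2\le a\,\mathbb E_\nu\Big[J_g(g^{-1}y)^\tau\,(g_*\mu)(B(y,2r))^2\Big].\tag{11}$$

For each pair $x,x'$, put $\ell=|x-x'|$ and choose measurably a unit vector $v$ with $x'=\exp_x(\ell v)$. There is $r_0=r_0(K)\in(0,1]$ such that, whenever $r\le r_0$, $g\in K$ and $gx,gx'\in B(y,2r)$,
$$J_g(g^{-1}y)\le2J_g(x),\qquad\ell\,|D_xg\,v|\le2|gx-gx'|\le8r.$$
Expand the square in (11) as an integral over $x,x'$, insert it in (10), and integrate in $y$ first. For $r\le r_0$ this gives
$$c_{L\mu}(r)\le C_M\,a\iint\mathbb E_\nu\Big[J_g(x)^\tau\,\mathbf 1_{\{\ell|D_xg\,v|/8\le r\}}\Big]d\mu\,d\mu.$$
Integrate against $b\,r^{-b-1}dr$ over $r\ge\varepsilon$. The range $r>r_0$ contributes at most $r_0^{-b}$ to $\mathcal E_\varepsilon(L\mu)$. The result then follows from
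$$\max(\ell|D_xg\,v|/8,\varepsilon)^{-b}\le8^d\big(1+|D_xg\,v|^{-b}\big)\max(\ell,\varepsilon)^{-b}.\qquad∎$$

We also need the usual comparison of energies with Sobolev norms. Let $b=d-2\delta$, and let $\mu^\varepsilon=e^{-\varepsilon^2\Delta}\mu$, which is a probability density. Then
$$W_1(\mu,\mu^\varepsilon)\le C\varepsilon,\qquad\|\mu^\varepsilon\|_{-\delta}^2\le C\,\mathcal E_\varepsilon(\mu).\tag{12}$$
Both follow from the Gaussian upper bound for the heat kernel $p_t$. For the second, insert $p_t(x,x')\le C\big(1+\max(\sqrt t,|x-x'|)^{-d}\big)$ in
$$\|\mu^\varepsilon\|_{-\delta}^2=\Gamma(\delta)^{-1}\iint\int_0^\infty t^{\delta-1}e^{-t}\,p_{t+2\varepsilon^2}(x,x')\,dt\,d\mu\,d\mu.$$

## 5. Proof of Theorem B

**Step 1: quasi-compactness.** On densities, $L$ is the adjoint of $P$ and is given by $Lu=\mathbb E_\nu[J_{g^{-1}}\,u\circ g^{-1}]$. Since $K$ is bounded in $C^2$, $L$ is bounded on $H^1$ and on $H^{-1}$, uniformly in $\nu\in\mathcal P(K)$.

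By Proposition 1, there are $k_1$ and a neighbourhood $\mathcal U$ of $\nu_0$ on which $\Theta(\nu^{k_1})<1/16$. Proposition 3 gives a single projection $Q=Q_n$ such that
$$\|QL^{k_1}Q\|_{L^2\to L^2}\le1/2\qquad(\nu\in\mathcal U).$$
Interpolating with the uniform bounds on $H^{\pm1}$, we find $\delta\in(0,1/2)$ with
$$\|QL^{k_1}Q\|_{H^{\pm\delta}\to H^{\pm\delta}}\le3/4\qquad(\nu\in\mathcal U).\tag{13}$$
The remainder
$$L^{k_1}-QL^{k_1}Q=(1-Q)L^{k_1}+QL^{k_1}(1-Q)\tag{14}$$
has finite rank and is uniformly bounded from $H^{-\delta}$ to $H^\delta$. So $L$ has essential spectral radius less than $1$ on both $H^\delta$ and $H^{-\delta}$.

**Step 2: the peripheral spectrum.** For $|\zeta|\ge1$ and $j\ge1$, the operator $(\zeta-L)^j$ is Fredholm of index zero on both spaces. In passing from $H^\delta$ to $H^{-\delta}$, its kernel can only grow, while the kernel of its adjoint can only shrink. Since the index is unchanged, the two kernels coincide.

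All these generalized eigenfunctions therefore lie in $H^\delta\subset L^1$. As $L$ has norm one on $L^1$, there are no eigenvalues outside the closed unit disc and no Jordan blocks on the unit circle.

Suppose $Lu=\zeta u\ne0$ with $|\zeta|=1$, and write $u=\phi|u|$ with $|\phi|=1$. Then $|u|\le L|u|$, and the two sides have equal integrals, so $\mu=|u|m$ satisfies $L\mu=\mu$. The identity
$$\zeta\,\mu(M)=\iint\overline{\phi(gx)}\,\phi(x)\,d\mu(x)\,d\nu(g)$$
forces $\phi(x)=\zeta\phi(gx)$ almost everywhere. Hence $L(\phi^j|u|)=\zeta^j\phi^j|u|$ for all $j$, and $\phi^j|u|\in L^2$. There are finitely many eigenvalues on the unit circle, so $\zeta$ is a root of unity.

Consequently there are $q$, $\theta_0<1$ and a finite-rank projection $E$ with range in $H^\delta$, all depending on $\nu$, such that
$$\|L^{qi}-E\|_{H^{-\delta}\to H^{-\delta}}\le C\theta_0^i.\tag{15}$$

**Step 3: (R1) and stability.** Take $b=\tau d=d-2\delta$. By Proposition 1, after shrinking $\mathcal U$ there is $k_2$ with $C_M\Upsilon_\tau(\nu^{k_2})\le1/2$ on $\mathcal U$. Iterating Proposition 4 gives, for every probability measure $\mu$,
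$$\mathcal E_\varepsilon(L^{k_2n}\mu)\le2^{-n}\varepsilon^{-b}+C,\tag{16}$$
with $C$ uniform on $\mathcal U$.

Suppose $L^q\mu=\mu$. Let $n\to\infty$ through multiples of $q$, and then let $\varepsilon\to0$ in (12). We obtain $\|\mu\|_{-\delta}\le C$. By (15), $\mu=E\mu\in H^\delta$. Distinct ergodic stationary measures are linearly independent and $E$ has finite rank, so (R1) follows.

For a stationary density $u$, (13) and (14) give $\|u\|_\delta\le\frac34\|u\|_\delta+C\|u\|_{-\delta}$. This is the uniform $H^\delta$ bound.

As $\nu\to\nu_0$, stationary densities are thus precompact in $L^2$, and their limits are $\nu_0$-stationary. If $\nu_0$ has only one stationary measure, they all converge to it. Distinct ergodic densities are at $L^1$ distance $2$, so uniqueness persists near $\nu_0$.

**Step 4: (R2).** Let $\varepsilon_n=2^{-n/b}$ and $u=(L^{k_2n}\mu)^{\varepsilon_n}$. By (12) and (16), $\|u\|_{-\delta}\le C$. By (15), $Eu$ is an $L^q$-invariant probability density.

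Let $\Lambda\ge2$ bound the Lipschitz constants of the elements of $K$. Then $L$ is $\Lambda$-Lipschitz for $W_1$. Also $W_1$ is bounded by a constant times the $H^{-\delta}$ distance. Hence
$$W_1(L^{qi+k_2n}\mu,\,Eu)\le C\Lambda^{qi}\varepsilon_n+C\theta_0^i.$$
Take $i=\lfloor cn\rfloor$ with $c>0$ small. The right side is then exponentially small in $n$, uniformly in $\mu$.

Extra iterates can be absorbed into $\mu$. So, for some $\theta<1$ and every $j$, the measure $L^j\mu$ lies within $C\theta^j$ of an $L^q$-invariant probability measure. It follows that
$$W_1(L^{j+q}\mu,L^j\mu)\le C(\Lambda^q+1)\theta^j.$$
Thus $L^{qn}\mu$ converges exponentially fast. Its limit is $L^q$-invariant, so it lies in $H^\delta$ by Step 3.

**Step 5: (R3).** For continuous $\psi$, the martingale law of large numbers gives $\frac1n\sum_{j<n}(\psi-P\psi)(x_j)\to0$ almost surely. Hence, almost surely, every limit of the empirical measures is stationary.

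For Lipschitz $\phi$, (R2) shows that $\frac1n\sum_{j<n}P^j\phi$ converges uniformly to a continuous function $h$ with $Ph=h$. The bounded martingale $h(x_j)$ converges almost surely, say to $c_\phi$. Every limit of the empirical measures is carried by $\{h=c_\phi\}$. Each of its ergodic components $\mu'$ therefore satisfies
$$\int\phi\,d\mu'=\int h\,d\mu'=c_\phi.$$
Letting $\phi$ range over a countable dense family, we see that all components of all limits coincide. ∎

## 6. Proofs of Theorem A and Corollary D

We use the following observation. Let $(h_t)$ be a smooth finite-dimensional family of smooth diffeomorphisms, and let $t$ have a bounded, compactly supported density. Suppose $t\mapsto h_te$ is a submersion on the support, for every frame $e$. Then the law of $h_t$ is nondegenerate with $N=1$. For orthonormal $e$ this follows from the local form of submersions and compactness. For other frames it follows by right equivariance.

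Also, the lift of a vector field to $\mathcal F$, evaluated at a frame $e$ over $x$, depends only on its 1-jet at $x$. This identifies the space of such 1-jets with $T_e\mathcal F$.

**Proof of Theorem A.** Choose smooth vector fields $X_1,\dots,X_p$ whose 1-jets span at every point. Let $h_t$ be the composition of their flows for times $t_1,\dots,t_p$, with $t$ uniform in a small cube. Its law is nondegenerate with $N=1$.

Let $\nu\in\mathcal P(\mathcal O)$ be finitely supported, and let $g$ have law $\nu$, independently of $t$. The law of $h_t\circ g$ is nondegenerate. It lies in $\mathcal P(\mathcal O)$ for small cubes, and it tends to $\nu$ in the weak $C^r$ topology as the cube shrinks. So nondegenerate laws are dense. The union of the open neighbourhoods given by Theorem B is the required set. ∎

**Proof of Corollary D.** In each affine chart of $\mathbb{RP}^d$, the Lie algebra of $SL_{d+1}(\mathbb R)$ contains all affine vector fields. In the first case, $\nu_0$ is therefore nondegenerate and Theorem B applies.

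In the affine case, choose a closed ball $B$ that every element of $K$ maps into itself, and extend affine maps to $\mathbb{RP}^d$. Construct $h_t$ as above from vector fields that vanish on $B$ and whose 1-jets span near the hyperplane at infinity. For $\nu\in\mathcal P(K)$, let $\tilde\nu$ be the law of $g\circ h_t$.

For small $t$, the map $(g,t)\mapsto gh_te$ is a submersion. It is a submersion in $g$ when $h_te$ lies over $\mathbb R^d$, and in $t$ otherwise. So $\tilde\nu_0$ is nondegenerate, and $\tilde\nu$ is regular for $\nu$ near $\nu_0$. The unique $\nu$-stationary measure on $\mathbb R^d$ is supported in $B$, where $h_t$ is the identity. It is therefore $\tilde\nu$-stationary and has an $L^2$ density. ∎

## 7. A discrete-time Hörmander theorem

Let $Y$ be a closed Riemannian manifold of dimension $n$. Let $F$ be a smooth diffeomorphism of $Y$ and $X$ a smooth vector field with flow $\varphi_t$. Put $F_t=\varphi_t\circ F$. Consider the following condition at a point $y$:

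**(H)** The Lie algebra generated by $X$ and $F^*X$ spans $T_yY$.

For $t\in\mathbb R^{n+1}$, set
$$G_t=F_{t_{n+1}}\circ\dots\circ F_{t_1},\qquad j(y,t)=\det\big(\partial_tG_t(y)\,\partial_tG_t(y)^T\big).$$

**Lemma 5.** *Fix $y$ and $t^0$, and let $\gamma_k(t)=F_{t_k}\cdots F_{t_1}y$. If (H) holds at $\gamma_1(t^0),\dots,\gamma_n(t^0)$, then the Taylor series of $j(y,\cdot)$ at $t^0$ is nonzero.*

*Proof.* Use local coordinates and take Taylor series at $t^0$. Let $\mathbb K$ be the fraction field of $\mathbb R[[t-t^0]]$, and let $\mathcal S_k\subset\mathbb K^n$ be the span of the vectors $\partial_{t_i}\gamma_k$.

The smooth vector fields $W$ with $W\circ\gamma_k\in\mathcal S_k$ form a Lie algebra. Indeed, suppose $W\circ\gamma_k=D\gamma_k$ and $W'\circ\gamma_k=D'\gamma_k$, where $D,D'$ are $\mathbb K$-linear combinations of the $\partial_{t_i}$. The chain rule gives $[W,W']\circ\gamma_k=[D,D']\gamma_k\in\mathcal S_k$. This algebra contains $X$, because $X\circ\gamma_k=\partial_{t_k}\gamma_k$.

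Since $F_t^*X=F^*X$, differentiating $\gamma_{k+1}=F_{t_{k+1}}\gamma_k$ gives
$$\mathcal S_{k+1}=DF_{t_{k+1}}\big(\mathcal S_k+\mathbb K\,(F^*X)\circ\gamma_k\big).$$
If $\dim\mathcal S_{k+1}=\dim\mathcal S_k$, the algebra also contains $F^*X$, and (H) forces $\dim\mathcal S_k=n$. So the dimension increases until it reaches $n$, and $\dim\mathcal S_{n+1}=n$.

Some maximal minor of $\partial_tG_t(y)$ thus has nonzero Taylor series. Up to a positive factor, $j$ is the sum of the squares of these minors. ∎

The next argument follows the principle of Christ–Nagel–Stein–Wainger [CNSW] that a Jacobian of finite type gives a gain of regularity. A different discrete-time Hörmander theory, for schemes with small time step, is developed in [R].

**Proposition 6.** *Suppose (H) holds everywhere, and let $t$ have a compactly supported density $\psi$ of bounded variation. Then, for some $N$, the $N$-step transition probabilities of the chain driven by $F_t$ have uniformly bounded densities. Every stationary measure has a $C^\infty$ density.*

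*Proof.* Let $\Psi(t)=\prod_i\psi(t_i)$. For $0<\eta\le1$, let $\Psi_\eta$ be its mollification at scale $\eta$. Then $\|\Psi-\Psi_\eta\|_{L^1}\le C\eta$, and all the supports lie in a fixed cube $I$.

By Lemma 5, near each point of $Y\times I$ some directional derivative of $j$ in $t$, of finite order, is bounded away from zero. Recall the sublevel estimate: if $|h^{(k)}|\ge1$ on an interval, with $k\ge1$, then $\{|h|\le\eta\}$ has measure at most $C_k\eta^{1/k}$. By Fubini and compactness, there is $c\in(0,1]$ with
$$\sup_y\big|\{t\in I:j(y,t)\le2\eta\}\big|\le C\eta^c.$$

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $b_\eta(y,t)=\Psi_\eta(t)\chi(j(y,t)/\eta)$. Then
$$|b_\eta|\le C,\qquad|\nabla b_\eta|\le C/\eta,\qquad\sup_y\int|\Psi-b_\eta|\,dt\le C\eta^c.$$
For smooth $a$, define
$$T_a\phi(y)=\int a(y,t)\,\phi(G_ty)\,\Psi(t)\,dt,$$
and let $S_\eta$ be the same operator with $b_\eta$ in place of $\Psi$. Cauchy–Schwarz in $t$, followed by a change of variables in $y$, gives
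$$\|T_a-S_\eta\|_{L^2\to L^2}\le C\eta^{c/2}.$$

By Cramer's rule, where $j\ne0$, any first derivative of $\phi(G_ty)$ in $y$ has the form $j^{-1}\sum_ic_i\,\partial_{t_i}[\phi(G_ty)]$ with smooth $c_i$. Integration by parts in $t$ gives
$$\|S_\eta\|_{L^2\to H^1}\le C\eta^{-2}.$$
On frequencies of size $\lambda$, choose $\eta=\lambda^{-1/3}$. Summing over dyadic $\lambda$ shows that $T_a:L^2\to H^{c'}$ is bounded, with $c'=c/7$.

Derivatives of $T_a\phi$ are finite sums of operators $T_{a'}$ applied to $\phi$ and its derivatives. Hence $P^{n+1}=T_1$ maps $H^s$ to $H^{s+c'}$ for all integers $s\ge0$, and by interpolation for all real $s\ge0$.

The adjoint $L^{n+1}$ has the same form, with $G_t^{-1}$ in place of $G_t$. The family $FG_t^{-1}F^{-1}$ is the one associated with $(F^{-1},-X)$, with the parameters in reverse order. That pair also satisfies (H). So $L^{n+1}$ also gains a fixed positive amount of regularity.

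For large $N$, both $P^N$ and $L^N$ therefore map $L^2$ to $L^\infty$. By duality, $P^{2N}$ maps $L^1$ to $L^\infty$. Testing on continuous functions gives the uniform bound on transition densities. A stationary measure then has a bounded density $u$, and $u=L^ku$ for all $k$, so $u$ is smooth. ∎

## 8. Proof of Theorem C

Put $W=f^*V$, and consider the following condition at $x\in M$:

**(H₁)** The 1-jets at $x$ of the Lie algebra generated by $V$ and $W$ span the space of all 1-jets of vector fields at $x$.

That space has dimension $D=d+d^2$. Lifting vector fields to $\mathcal F$ preserves brackets, so (H₁) is condition (H) for the lifts of $f$ and $V$. It implies (H) on $M$, and it is open in $(x,V)$.

**Lemma 7.** *Let $\mathcal R$ be the set of $V$ for which (H₁) holds at every non-fixed point and every hyperbolic fixed point of $f$. Then $\mathcal R$ is residual. If all fixed points are hyperbolic, it is open and dense.*

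*Proof.* **Non-fixed points.** We use the jet argument of Lobry [L]. The non-fixed points are covered by countably many compact coordinate balls $B$ with $f(B)\cap B=\emptyset$. Near such a ball, $V$ and $W$ can be perturbed independently. By Thom's transversality theorem, it suffices to show that the jets of pairs violating (H₁) lie in a finite union of submanifolds of codimension greater than $d$.

The condition $V(x)=W(x)=0$ has codimension $2d$. Where $V(x)\ne0$, consider the matrix whose columns are the 1-jets of
$$\mathrm{ad}_V^{2k}W,\qquad1\le k\le D+d.$$
This matrix depends smoothly on a finite jet of $(V,W)$, and linearly on the jet of $W$. In coordinates with $V=\partial_1$, its entries are the distinct derivatives $\partial_1^{2k}W(x)$ and $\partial_i\partial_1^{2k}W(x)$. So the map from jets to matrices is a submersion. The matrices of rank less than $D$ form a finite union of submanifolds of codimension at least $d+1$. The case $W(x)\ne0$ is symmetric.

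Thus (H₁) holds throughout $B$ for an open and dense set of $V$.

**A hyperbolic fixed point $p$.** It suffices to find one field $V_1$ satisfying (H₁) at $p$. A determinant of 1-jets of brackets is polynomial along the line $V+s(V_1-V)$, so density then follows.

Take coordinates with $p=0$, and let $A=D_0f$. Choose $v=V(0)\ne0$, not an eigenvector of $A$ unless $A$ is scalar. Put $w=A^{-1}v$ and $B_k=\mathrm{ad}_V^kW$, where $k\ge4$.

Add to $V$ a field equal near $0$ to a homogeneous polynomial field $R$ of degree $l\in\{k,k+1\}$. Expanding the brackets shows that $B_k$ changes by
$$\mathcal TR+O(|x|^{l-k+1}),\qquad\mathcal TR=\partial_v^k(A^*R)-\partial_v^{k-1}\partial_wR,$$
where $A^*R=A^{-1}R\circ A$. Indeed, the terms of lowest degree contain $R$ once and the constant parts of all the other fields. Those with innermost bracket $[v,w]=0$ vanish.

The map $\mathcal T$ is onto the homogeneous fields of degree $l-k$:

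- If $A=\lambda I$, then $\mathcal TR=(\lambda^{l-1}-\lambda^{-1})\partial_v^kR$, and $|\lambda|\ne1$.
- Otherwise, choose a linear form $\ell$ with $\ell(v)=0$ and $\ell(Av)=1$. Take $R=\ell^ka$, with $a$ a constant or linear field. Then $\partial_v^{k-1}R=0$. In linear coordinates with $v=\partial_1$ and $\ell\circ A=x_1$, we get $\mathcal TR=\partial_1^k(x_1^kA^*a)$, which is a bijective function of $a$.

Using first $l=k$ and then $l=k+1$, we can prescribe the 1-jet of $B_k$ at $0$. This does not change the 1-jets of $B_{k'}$ for $k'\le k-2$. Doing so for $k=4,6,\dots,2D+2$ produces a basis of 1-jets.

Hyperbolic fixed points are isolated, hence countable, so $\mathcal R$ is residual. If all fixed points are hyperbolic, $\mathcal R$ is defined by (H₁) on the compact manifold $M$, so it is also open. ∎

**Proof of (a).** Let $V\in\mathcal R$, and let $\mu=\mu_{ac}+\mu_s$ be the Lebesgue decomposition of a stationary measure. As observed in [Y], both parts are invariant under $L$. Indeed, $L\mu_{ac}$ is absolutely continuous and at most $\mu$, so it is at most $\mu_{ac}$, and the masses agree.

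Let $\mathcal N$ be a Lebesgue-null Borel set carrying $\mu_s$. Then, for $\mu_s$-almost every $x$,
$$P^k\mathbf 1_{\mathcal N}(x)=1\quad\text{for all }k.\tag{17}$$

If $x$ is not fixed by $f$, neither is any $f^kx$. Lemma 5 with $t^0=0$ shows that $t\mapsto G_tx$ is a submersion on a nonempty open subset of $(-\epsilon,\epsilon)^{d+1}$. Hence $P^{d+1}\mathbf 1_{\mathcal N}(x)<1$, and (17) fails.

Suppose $x$ is fixed but its $V$-orbit contains a non-fixed point. As long as the chain stays at fixed points, it moves along that orbit. Since the set of non-fixed points is open, the chain reaches it with positive probability. So (17) fails at $x$ as well. This proves (a).

**Proof of (b).** Condition (H) now holds on all of $M$, so Proposition 6 applies.

**Proof of (c).** By Borel's theorem [B], $SL_d(\mathbb R)$ has a cocompact lattice. Adjoining the scalars $2^{\mathbb Z}$ gives a cocompact lattice $\Gamma\subset GL_d(\mathbb R)$. The lifts of $f$ and $V$ descend to the closed manifold $\mathcal F/\Gamma$ and satisfy (H) there.

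Let $\kappa$ have a density of bounded variation. Proposition 6 gives uniformly bounded $N$-step transition densities on $\mathcal F/\Gamma$. The covering map locally preserves volume, so the same bound holds on $\mathcal F$. Thus $\nu_\kappa$ is nondegenerate.

Such $\kappa$ are weakly dense and include the uniform distribution. The map $\kappa\mapsto\nu_\kappa$ is continuous. Theorem B, with $K=\{\varphi_t\circ f:|t|\le\epsilon\}$, gives the required open and dense set.

Finally, let $f$ be transitive and $\kappa$ uniform. Two distinct ergodic stationary densities $u_1,u_2$ would be continuous by (b), so $\{u_1>0\}$ and $\{u_2>0\}$ would be disjoint nonempty open sets. The support of $u_1$ is forward invariant under $f$, because $f$ lies in the support of $\nu_\kappa$. It has nonempty interior and misses $\{u_2>0\}$, contradicting transitivity. So the stationary measure is unique, and Theorem B extends uniqueness to nearby $\kappa$. ∎

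**Remark.** Parts (a) and (b) use only condition (H) on $M$, which is unchanged when $V$ is multiplied by a positive function. They therefore also hold for generic smooth *unit* vector fields, the normalization used in [Y].
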